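# Uniquely ergodic perturbations of horocycle flows on compact quotients of PSL(2,ℝ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the uniquely ergodic flows among all small, smooth, volume-preserving perturbations of the horocycle flow of a compact hyperbolic surface. The direction of the perturbation is arbitrary. We prove that unique ergodicity is equivalent to the vanishing of the flux, the helicity and the Ruelle invariant. It forces the flow to be parabolic and topologically conjugate to a time-change of the horocycle flow of a nearby hyperbolic metric. The proof combines a KAM scheme with renormalization by the geodesic flow, and controls the infinitely many cohomological obstructions by Hopf's integration of the Riccati equation.

*2020 Math. Subj. Class.:* 37C15, 37A17, 37C40.

## 1. Introduction

This paper asks which perturbations of a unipotent flow still behave like a unipotent flow. We study the basic example, the horocycle flow of a compact hyperbolic surface. It is uniquely ergodic [Fu], and its nearby orbits separate quadratically in time. Both properties are fragile, since the flow is a limit of Anosov flows and also of periodic flows.

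The best understood perturbations are time-changes, which keep the orbits. Their mixing, spectral and rigidity properties were studied by Marcus [M1], Forni and Ulcigrai [FU], Ratner [R1], Artigiani, Flaminio and Ravotti [AFR], and Lindenstrauss and Wei [LW]. On quotients of SL(3,ℝ), Ravotti [Ra] obtained parabolic, mixing perturbations which move the orbits, by adding a component in a commuting direction; see also [RW]. In all these works the direction of the perturbation is prescribed. Arbitrary perturbations have been treated by KAM methods for parabolic actions of higher rank [DaK, Wa], where cocycle rigidity is available. For a single horocycle flow the linearized problem has infinitely many obstructions, by the work of Flaminio and Forni [FF].

Here we allow every small volume-preserving perturbation. We prove that, if the new flow is uniquely ergodic, then a homeomorphism takes its orbits to the orbits of the horocycle flow of some hyperbolic metric (Theorem 2). Thus, up to topological conjugacy, time-changes and deformations of the lattice account for all such perturbations. Moreover, finitely many classical invariants detect them, in spite of the infinitely many linear obstructions. To our knowledge, no such classification was known for a one-parameter unipotent flow on a semisimple quotient.

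The closest earlier result is due to Paternain [Pa]. He proved, without any smallness assumption, that the magnetic flow of a Riemannian metric and a 2-form on a surface of higher genus is a horocycle flow if its Liouville action and asymptotic Maslov index vanish. We use the same two invariants and, as he does, Hopf's argument [Ho]. For magnetic flows that argument ends in an exact equality case. For a general vector field it holds only up to a quadratic error, and it says nothing about the obstructions coming from holomorphic differentials.

We therefore use Hopf's argument at each step of an iteration. The idea of letting a dynamical hypothesis control the obstructions in a KAM scheme is due to Dolgopyat and Krikorian [DoK]. In our case, Hopf's argument (§3) shows that the obstructions expanded by the geodesic flow are superlinearly small. Quadratic differentials are absorbed by changing the metric. Differentials of higher degree are neither small nor removable, but the geodesic flow contracts them (§4). The iteration is carried out in §5, and the conjugacy is built in §6. The iteration needs a way to renormalize without losing derivatives, whose proof is postponed to §7. In §8 we show by a min-max argument that an exact perturbation has either a closed orbit or an orbit of bounded rotation. The proof of Theorem 2 is completed in §9.

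## 2. Preliminaries

Let $\Gamma$ be a torsion-free cocompact lattice in $G=\mathrm{PSL}(2,\mathbb R)$. Put $\Sigma=\Gamma\backslash\mathbb H^2$ and $\mathcal M=\Gamma\backslash G$. The matrices $U=E_{1,2}$, $H=\frac12(E_{1,1}-E_{2,2})$ and $V=E_{2,1}$ define a frame on $\mathcal M$, with
$$[H,U]=U,\qquad [H,V]=-V,\qquad [U,V]=2H.$$
We write $\varphi^Z_t$ for the flow of a vector field $Z$; the horocycle flow is $\varphi^U_t$. Hats denote the dual coframe, and
$$\omega=\widehat U\wedge\widehat H\wedge\widehat V,\qquad \Omega_0=U\lrcorner\,\omega=\widehat H\wedge\widehat V=d\widehat V. \tag{1}$$

We identify $\pi\colon\mathcal M\to\Sigma$ with the unit tangent bundle so that $Y=\frac12(U+V)$ generates the geodesic flow and $\Theta=\frac12(U-V)$ rotates the fibres. Then $d\pi(U)=v$ at the point $v$. Also $\widehat V=\frac12(\widehat Y-\widehat\Theta)$, where $\widehat Y$ is the Liouville form and $\widehat\Theta$ is the Levi-Civita connection form.

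The norm $\|\cdot\|_r$ is the $C^r$ norm defined by words in $U,H,V$. The norm $\|\cdot\|'_r$ uses only words in $H,V$. Norms of tensors are those of their components, and $W^r$ denotes the $L^2$ Sobolev space. We use freely the interpolation inequalities, the smoothing operators, and the tame estimates for products, compositions, inverses and flows [Ha].

Up to a time-change, a volume-preserving flow is described by a closed 2-form. If $\Omega=\Omega_0+\beta$ is closed and $\|\beta\|_1$ is small, then
$$\Omega=X\lrcorner\,\rho\omega,\qquad X=U+\xi,\qquad \xi=aH+bV, \tag{2}$$
where $\rho=1+\beta(H,V)$, $\rho a=\beta(V,U)$ and $\rho b=\beta(U,H)$. The flow $\phi_t$ of $X$ preserves $\Omega$ and $\rho\omega$.

We trivialize $T\mathcal M/\mathbb RX$ by $(H,V)$. Let $\Delta_t(x)$ be the variation of the argument of $D\phi_s(H_x)$ for $s$ from $0$ to $t$. Replacing $H_x$ by another vector changes this variation by less than $\pi$. Hence $\Delta_t$ is an additive cocycle up to a bounded error.

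**Definition 1.** The *Ruelle invariant* [Ru] of $\Omega$ is $\mathrm{Ru}(\Omega)=\lim_{t\to\infty}\frac1t\int\Delta_t\,\rho\omega$. If $\Omega=d\theta$ is exact, that is, if its flux vanishes, its *helicity* is $\mathrm{Hel}(\Omega)=\int\theta\wedge\Omega$.

As in [Ra], a flow is called *parabolic* if its differential grows at most polynomially in time. Our result is the following.

**Theorem 2.** *There exist $k\in\mathbb N$ and $\epsilon_0>0$, depending on $\Gamma$, with the following property. Let $\widetilde U$ be a smooth vector field whose flow $\{\widetilde h_t\}$ preserves a smooth volume $\lambda\omega$, with*
$$\|\widetilde U-U\|_k+\|\lambda-1\|_k\le\epsilon_0 .$$
*Put $\Omega=\widetilde U\lrcorner\,\lambda\omega$. The following are equivalent.*

*(a) The flow $\{\widetilde h_t\}$ is uniquely ergodic.*

*(b) The flow is minimal, $\Omega$ is exact, and $\mathrm{Hel}(\Omega)=0$.*

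*(c) The form $\Omega$ is exact and $\mathrm{Hel}(\Omega)=\mathrm{Ru}(\Omega)=0$.*

*(d) There are a hyperbolic metric $g$ on $\Sigma$ and a Hölder continuous homeomorphism $F\colon\mathcal M\to T^1(\Sigma,g)$ which conjugates $\{\widetilde h_t\}$ to a continuous time-change of the horocycle flow of $g$.*

*If these conditions hold, the flow is parabolic, with $\|D\widetilde h_t\|_\infty=O(t^2)$.*

*Remark 1.* The change of metric cannot be avoided, since horocycle flows of non-isometric surfaces are not orbit equivalent [M2]. We do not claim that $F$ is smooth. The linear obstructions given by differentials of degree at least three suggest that in general it is not.

*Remark 2.* We do not know whether minimality alone implies (d). The proof also uses that the weights of the discrete series are integers, so it does not cover fibrewise covers of $\mathcal M$; compare the deformations studied by Barbot [Ba].

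## 3. The Riccati equation

Let $\Omega$ be as in (2). Modulo $X$,
$$[X,H]\equiv(a-Ha)H+(2b-Hb)V,\qquad [X,V]\equiv(2-Va)H-(a+Vb)V.$$
Hence a transverse vector $yH+zV$ carried by the flow satisfies
$$\dot y=(Ha-a)y-(2-Va)z,\qquad \dot z=(Hb-2b)y+(a+Vb)z, \tag{3}$$
and its slope $r=z/y$ satisfies
$$Xr=(H-2)b+(2a+Vb-Ha)\,r+(2-Va)\,r^2. \tag{4}$$
The next lemma is standard; compare [CGIP].

**Lemma 3.** *The following are equivalent: (i) $\mathrm{Ru}(\Omega)=0$; (ii) no non-zero solution of (3) has two zeros of $y$; (iii) $\sup_{t,x}|\Delta_t(x)|<\infty$. If they hold, there is a bounded measurable function $r$ on $\mathcal M$ which solves (4) along every orbit.*

*Proof.* Since $2-Va>0$, the line $y=0$ is always crossed transversally and in the positive sense. So (ii) implies (iii), which implies (i).

If (ii) fails, there are an open set $O$ and $t_1>0$ such that every solution starting over $O$ has a zero of $y$ in $[0,t_1]$. The number of zeros in $[0,t+t_1]$ is then at least $t_1^{-1}\int_0^t1_O\circ\phi_s\,ds$. Integrating gives $\mathrm{Ru}(\Omega)>0$.

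Assume (ii). Let $r_s(x)$ be the slope at $x$ of the solution with $y=0$ at time $-s$. For $s\ge1$ it is increasing in $s$ and lies between the continuous functions $r_1$ and $r_{-1}$. Take $r=\lim_{s\to\infty}r_s$. ∎

**Definition 4.** We call $\Omega$ *null* if it is exact and $\mathrm{Hel}(\Omega)=\mathrm{Ru}(\Omega)=0$.

Below we multiply forms by positive constants, push them forward by diffeomorphisms, and make small changes of the frame. Each operation acts on $T\mathcal M/\mathbb RX$ by a field of matrices close to a constant one. It therefore preserves condition (iii), and takes null forms to null forms.

**Proposition 5.** *Let $\Omega=\Omega_0+d\alpha$ be null, with $\|\alpha\|_2\le\varepsilon$ small, and put $f=\alpha(U)$. Then $|\int f\omega|\le C\varepsilon^2$, and*
$$(H-1)(H-2)f=Ur_1+E_1,\qquad \|r_1\|_{L^2}\le C\varepsilon,\qquad \|E_1\|_{W^{-2}}\le C\varepsilon^2 .$$

*Proof.* By (1), $0=\mathrm{Hel}(\Omega)=2\int f\omega+\int\alpha\wedge d\alpha$, which gives the first claim. Next,
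$$\rho b=d\alpha(U,H)=(1-H)f+U(\alpha(H)).$$
In particular $\int b\,\omega=O(\varepsilon^2)$, and so $\int(H-2)b\;\rho\omega=O(\varepsilon^2)$.

Integrate (4) against the invariant measure $\rho\omega$. The left side integrates to zero, so $\|r\|_{L^2}^2\le C\varepsilon^2+C\varepsilon\|r\|_{L^2}$. Thus $\|r\|_{L^2}\le C\varepsilon$.

The last two terms of (4) are then $O(\varepsilon^2)$ in $L^1\subset W^{-2}$. The distributional derivative $\xi r$ is $O(\varepsilon^2)$ in $W^{-1}$. Hence $Ur=(H-2)b+O(\varepsilon^2)$ in $W^{-2}$. Since $(H-2)U=U(H-1)$, the claim holds with $r_1=(H-1)(\alpha(H))-r$. ∎

## 4. The cohomological equation

We regard $\mathcal M$ as the bundle of oriented directions of $\Sigma$, so that every hyperbolic metric gives a frame on it. Fix a smooth family $g_p$ of hyperbolic metrics, with $p$ in the closed unit ball of a Euclidean space, which is a local slice of Teichmüller space through the given metric $g_0$. All constants below are uniform in $p$. We mention $p$ only when it varies.

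Fix $0<\delta\le\frac14$ such that the first Laplace eigenvalue of every $g_p$ is at least $2\delta(1-2\delta)$. Put $\tau=\delta/9$.

The Casimir operator is $\square=-H^2+H-UV$. We define $W^r$ by powers of $1+\square-2\Theta^2$, so that bounded functions of $\square$ act boundedly on it. A real smooth function decomposes as
$$f=\bar f+f_++\sum_{n\ge1}f_n .$$
Here $\bar f$ is the mean. The term $f_+$ lies in the principal and complementary series, where $\square\ge2\delta(1-2\delta)$. The term $f_n$ lies in the discrete series of extremal weight $\pm n$, where $\square=n(1-n)$.

We need the following result of Flaminio and Forni [FF, Theorems 1.1 and 4.1]. In an irreducible discrete series representation of extremal weight $\pm n$, the $U$-invariant distributions form a line. A generator $\mathcal D$ is continuous on $W^s$ for $s>n$, and does not vanish on the extremal vector. If $f\in W^s$ and $\mathcal D(f)=0$, then $f=Uw$ with $\|w\|_{W^t}\le C\|f\|_{W^s}$ for $t<s-1$.

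For $n=1,2$ the extremal vectors are the holomorphic 1-forms and quadratic differentials, and their conjugates. Therefore
$$f_1+f_2=Uw+\kappa(v)+q(v,v),\qquad \|w\|_{W^r}+|\kappa|+|q|\le C_r\|f\|_{W^{r+3}}, \tag{5}$$
where $\kappa$ is a harmonic 1-form and $q$ is a trace-free, divergence-free symmetric tensor on $\Sigma$.

Fix a smooth probability density $\chi$ supported in $[-1,1]$, and a number $T_0\ge2$. On functions and forms, define
$$R_t=(\varphi^H_t)_*,\qquad A=\int\chi(s)(\varphi^U_s)^*\,ds,\qquad L=T_0\,A\,R_{\log T_0}.$$
We have
$$UR_t=e^tR_tU,\quad HR_t=R_tH,\quad VR_t=e^{-t}R_tV,\quad R_t(\widehat U,\widehat H,\widehat V)=(e^t\widehat U,\widehat H,e^{-t}\widehat V). \tag{6}$$
On functions, $A$ commutes with $U$, and $A=I+UB$ with $B$ bounded on every $W^r$.

On functions, the operators $AR_t$, $t\ge0$, are uniformly bounded on $C^r$ and on $W^r$, for each integer $r\ge0$. Indeed, by the Poincaré–Birkhoff–Witt theorem, a derivative of $Af$ is an average, with smooth weights, of terms $(U^jDf)\circ\varphi_s^U$, where $D$ is a word in $H,V$. The factors $U$ are removed by integrating by parts in $s$. By (6), $R_t$ does not increase the norm of $Df$.

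If $T=T_0^m$, then $L^m=TA'AR_{\log T}$, where $A'$ is an average of operators $(\varphi^U_s)^*$ with $|s|\le1$. Hence, for a 1-form $\alpha$,
$$(L^m\alpha)(U)=T^2A'AR_{\log T}\big(\alpha(U)\big),\qquad \|L^m\alpha\|_r\le C_rT^2\|\alpha\|_r. \tag{7}$$

Our main tool here is a differential equation of the kind used by Ratner [R2] and Burger [Bu]. For a smooth function $h$, the function $y(t)=AR_th$ satisfies
$$y''+y'+\square y=-U\big(e^{-t}AR_tVh\big). \tag{8}$$
This follows from (6) and the identity $H^2-H+\square=-UV$.

**Lemma 6.** *(i) For $n\ge3$ and $t\ge0$, we have $AR_tf_n=e^{-nt}Af_n+Uw$, with $\|w\|_{W^r}\le C_r\|f_n\|_{W^{r+1}}$. The constant does not depend on $n$ or $t$.*

*(ii) If $f$ is as in Proposition 5, then $f_+=Uw+E_+$, with*
$$\|w\|_{W^r}+\|E_+\|_{W^r}\le C_r\|f\|_{W^{r+6}},\qquad \|E_+\|_{W^{-5}}\le C\varepsilon^{1+\delta/3}.$$

*Proof.* (i) Take $h=f_n$ in (8). The left side is $(\partial_t-n+1)(y'+ny)$. Since $y'+ny$ is bounded,
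$$y'(t)+ny(t)=U\int_t^\infty e^{-(n-1)(s-t)}e^{-s}AR_sVf_n\,ds .$$
Solving for $y(t)$ in terms of $y(0)=Af_n$ gives the claim.

(ii) Take $h=(H-1)(H-2)f_+$, and put
$$J(t)=e^{t/2}\,\frac{\sinh\big(t\sqrt{1/4-\square}\big)}{\sqrt{1/4-\square}}.$$
Then $J''-J'+\square J=0$, $J(0)=0$ and $J'(0)=I$. By the choice of $\delta$, the operators $J(t)$ and $J'(t)$ have norm at most $Ce^{(1-\delta)t}$ on the $+$ component of every $W^r$.

The derivative of $Jy'+(J-J')y$ is $J(y''+y'+\square y)$. Integrating, and using (8) and $y(0)=h+UBh$, we get $h=Uw_1+E_2$, where
$$w_1=-Bh-\int_0^tJ(s)e^{-s}AR_sVh\,ds,\qquad E_2=-J(t)y'(t)-(J-J')(t)y(t).$$
We have $\|w_1\|_{W^r}\le C_r\|h\|_{W^{r+1}}$, uniformly in $t$.

Project the identity of Proposition 5 to the $+$ component. This gives $R_th=e^{-t}UR_t(r_1)_++R_t(E_1)_+$. The operator $AU$ is bounded on every $W^r$, we have $HU=U(H+1)$, and $R_t$ has norm at most $Ce^{2t}$ on $W^{-2}$. Since $y'=-AHR_th$,
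$$\|y(t)\|_{W^{-3}}+\|y'(t)\|_{W^{-3}}\le C(e^{-t}\varepsilon+e^{2t}\varepsilon^2).$$
Choose $e^t=\varepsilon^{-1/3}$. Then $\|E_2\|_{W^{-3}}\le C\varepsilon^{1+\delta/3}$.

Finally,
$$H(H+1)h=(\square+UV)(\square+2+UV)f_+=\square(\square+2)f_++UV(2\square+2+UV)f_+ .$$
Also $H(H+1)Uw_1=U(H+1)(H+2)w_1$. The operator $\square(\square+2)$ has a bounded inverse on the $+$ component. The claim follows with $E_+=\square^{-1}(\square+2)^{-1}H(H+1)E_2$. Its bound in $W^r$ comes from $E_+=f_+-Uw$. ∎

**Lemma 7.** *For every trace-free, divergence-free tensor $q$ of $g_p$, there is $\dot p$ with $|\dot p|\le C|q|$ and the following property. The derivative $\dot\theta$ of $\widehat V$ in the direction $\dot p$ satisfies $\dot\theta(U)=q(v,v)+\kappa'(U)$, where $\kappa'$ is a closed 1-form on $\mathcal M$ with $\|\kappa'\|_r\le C_r|q|$.*

*Proof.* Choose $\dot p$ so that the variation of the metric is $4q+\mathscr L_Zg_p$, for a vector field $Z$ on $\Sigma$. The form $\widehat V=\frac12(\widehat Y-\widehat\Theta)$ depends naturally on the metric. So the second summand contributes a Lie derivative of $\widehat V$, which agrees on $U$ with an exact form.

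The first summand changes $\widehat Y(U)$ by $2q(v,v)$. It preserves the area form and the curvature to first order, and hence preserves $d\widehat\Theta$. So the corresponding variation of $\widehat\Theta$ is closed. ∎

From now on $k$ is a large integer and $\epsilon$ is a small parameter. We write $P\preceq Q$ if $P\le C\epsilon^{-c/k}Q$, where $c$ is an absolute constant and $C$ may depend on $\Gamma$, $k$ and $T_0$. If
$$\|\beta\|_0\le\epsilon,\qquad \|\beta\|_{k-1}\le C\epsilon^{-8}, \tag{9}$$
then interpolation gives $\|\beta\|_r\preceq\epsilon$ for all $r$ up to any absolute bound.

**Proposition 8.** *Let $\Omega=\Omega_0+\beta$ be null and satisfy (9), and let $T=T_0^m\le\epsilon^{-\tau}$. There are a vector field $\eta$ and a direction $\dot p$ such that*
$$L^m\beta=\mathscr L_\eta\Omega_0+d\dot\theta+e,$$
*where, for an absolute constant $c_0$,*
$$|\dot p|+\|\eta\|_3\preceq T^2\epsilon,\qquad \|\eta\|_{k-c_0}\le CT^2\epsilon^{-8},\qquad \|e\|_0\preceq\epsilon/T .$$

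*Proof.* By Hodge theory, $\beta=d\alpha$ with $\|\alpha\|_r\le C_r\|\beta\|_r$. Put $f=\alpha(U)$. Apply $T^2A'AR_{\log T}$ to each component of $f$. This operator takes $Uw$ to $U(TA'AR_{\log T}w)$.

- The mean contributes a constant $\preceq T^2\epsilon^2$, by Proposition 5.
- For $f_+$ we use Lemma 6(ii). Interpolating between $W^{-5}$ and $W^{k-7}$ gives $\|E_+\|_{W^3}\preceq\epsilon^{1+\delta/3}$. So the contribution is a coboundary plus a term whose $C^1$ norm is $\preceq T^2\epsilon^{1+\delta/3}\le\epsilon/T$.
- The components with $n\ge3$ are mutually orthogonal in every $W^r$. By Lemma 6(i), they contribute a coboundary plus a term whose $C^1$ norm is $\preceq T^2\cdot T^{-3}\epsilon$.
- To the image of $f_1+f_2$ we apply (5).

By (7), we obtain
$$(L^m\alpha)(U)=Uw+\kappa(v)+q(v,v)+E,\qquad\|E\|_1\preceq\epsilon/T.$$
Each of the four terms has $C^r$ norm at most $C_rT^2\|\beta\|_{r+c}$, with $c$ absolute.

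Let $\dot p$, $\dot\theta$ and $\kappa'$ be given by Lemma 7. The 1-form
$$L^m\alpha-dw-\pi^*\kappa-\dot\theta+\kappa'-E\widehat U$$
vanishes on $U$. So it equals $\eta\lrcorner\,\Omega_0$ for a unique $\eta\in\mathrm{span}(H,V)$. Take the exterior derivative and put $e=d(E\widehat U)$. ∎

## 5. Renormalization

By (6), $R_t$ multiplies derivatives along $U$ by $e^t$. Uncorrected, this would destroy the high norms. The next proposition restores regularity along $U$ by averaging along the perturbed flow, with no loss of derivatives. It is proved in §7.

**Proposition 9.** *Let $k\ge3$. There is $C_k$ such that, if $\|\beta\|_2\le1/C_k$, there is a diffeomorphism $\Phi$ with $\mathrm{dist}_{C^1}(\Phi,\mathrm{id})\le C_k\|\beta\|_1$ for which the data $\beta^\sharp,\xi^\sharp$ of $\Phi_*\Omega$ satisfy*
$$\|\beta^\sharp-A\beta\|_0\le C_k\|\beta\|_2^2,$$
$$\|\xi^\sharp\|_k\le C_k\big(\|\xi\|'_k+\|\beta\|_1\|\xi\|_k\big),$$
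$$\|\beta^\sharp\|_{k-1}\le C_k\big(\|\beta\|'_{k-1}+\|\xi\|_k+\|\beta\|_1\|\beta\|_{k-1}\big).$$

Fix $T_0\ge4C_k$, so large that $L$ has norm at most $T_0^3$ on continuous 2-forms. Put
$$N(\Omega)=\|\xi\|_k+T_0^{-k}\|\beta\|_{k-1}.$$
Let $\mathcal R\Omega$ be the result of applying Proposition 9 to $T_0R_{\log T_0}\Omega$. Note that $T_0R_{\log T_0}$ fixes $\Omega_0$. By (6), it multiplies the norms $\|\cdot\|'_r$ of $\beta$ and $\xi$ by at most $T_0^2$, and the norms $\|\cdot\|_r$ by at most $T_0^{r+2}$. So, if $\|\beta\|_2$ is small enough in terms of $k$ and $T_0$,
$$N(\mathcal R\Omega)\le4C_kT_0^2N(\Omega)\le T_0^3N(\Omega),\qquad \|\mathcal R\Omega-\Omega_0-L\beta\|_0\le C\|\beta\|_2^2. \tag{10}$$
It is essential that the exponent $3$ does not depend on $k$.

We write $\Omega_{(p)}$ and $N_p$ for $\Omega_0$ and $N$ in the frame of $g_p$. A pair $(\Omega,p)$ is *$\epsilon$-admissible* if $\Omega$ is null, $\|\Omega-\Omega_{(p)}\|_0\le\epsilon$ and $N_p(\Omega)\le\epsilon^{-8}$.

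**Proposition 10.** *Let $k$ be large enough, and then $\epsilon$ small enough. Let $(\Omega,p)$ be $\epsilon$-admissible, with $|p|\le\frac12$. Let $m$ be the largest integer with $T=T_0^m\le\epsilon^{-\tau}$. There are a parameter $p'$ and diffeomorphisms $G_0,\dots,G_{m-1}$ such that, with $\Omega^0=\Omega$ and $\Omega^{i+1}=T_0(G_i)_*\Omega^i$:*

*(i) the quantities $|p'-p|$, $\|\Omega^i-\Omega_{(p)}\|_1$ and $\mathrm{dist}_{C^1}(G_i,\varphi^H_{\log T_0})$ are at most $\epsilon^{1/2}$;*

*(ii) the pair $(\Omega^m,p')$ is $\epsilon^{1+\tau/2}$-admissible.*

*Proof.* Write $\mathcal R^i\Omega=\Omega_{(p)}+\beta^i$. We claim that, for $i\le m$,
$$N_p(\mathcal R^i\Omega)\le T_0^{3i}\epsilon^{-8},\qquad\|\beta^i\|_0\le2T_0^{3i}\epsilon .$$
If this holds for the indices $l<i$, interpolation gives $\|\beta^l\|_2\preceq T_0^{3l}\epsilon$. This is small, so (10) applies. It gives the first bound, and also
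$$\|\beta^i-L^i\beta^0\|_0\preceq\sum_{l<i}T_0^{3(i-1-l)}T_0^{6l}\epsilon^2\preceq T_0^{6i}\epsilon^2 .$$
The second bound follows, since $\tau\le1/36$. In particular $\|\beta^m\|_2\preceq T^3\epsilon$.

Let $\eta$ and $\dot p$ be given by Proposition 8, and put $p'=p+\dot p$. Let $\eta_*$ be the smoothing of $\eta$ at frequency $\epsilon^{-11/(k-c_0-1)}$. Then
$$\|\eta-\eta_*\|_1\le\epsilon^2,\qquad\|\eta_*\|_3\preceq T^2\epsilon,\qquad\|\eta_*\|_{k+1}\preceq T^2\epsilon^{-8}.$$
Let $\Xi$ be the time-one map of $\eta_*$. Put $\Omega^i=\mathcal R^i\Omega$ for $i<m$, and $\Omega^m=\Xi_*\mathcal R^m\Omega$. The maps $G_i$ are the corresponding compositions $\Phi\circ\varphi^H_{\log T_0}$, followed by $\Xi$ at the last step. All quantities in (i) are $\preceq T^3\epsilon$, which proves (i).

In the $C^0$ norm, and up to errors $\preceq T^6\epsilon^2+\epsilon/T$, we have
$$\Omega^m\approx\Omega_{(p)}+L^m\beta^0-\mathscr L_{\eta_*}\Omega_{(p)}\approx\Omega_{(p)}+d\dot\theta\approx\Omega_{(p')}.$$
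Hence $\|\Omega^m-\Omega_{(p')}\|_0\preceq\epsilon^{1+\tau}$. The tame estimates give
$$N_{p'}(\Omega^m)\le C\big(1+N_p(\mathcal R^m\Omega)+\|\eta_*\|_{k+1}\big)\preceq\epsilon^{-8-3\tau}.$$
Choose $k$ so that the exponents $c/k$ hidden in $\preceq$ are less than $\tau/4$. For small $\epsilon$, these two quantities are at most $\epsilon^{1+\tau/2}$ and $\epsilon^{-8-4\tau}$ respectively. This is (ii). ∎

## 6. Construction of the conjugacy

**Proposition 11.** *If $\Omega$ is null and $\|\Omega-\Omega_0\|_k$ is small enough, then condition (d) of Theorem 2 holds and $\|D\widetilde h_t\|_\infty=O(t^2)$.*

*Proof.* The pair $(\Omega,0)$ is $\epsilon$-admissible for a small $\epsilon$. Iterate Proposition 10, with $\epsilon_1=\epsilon$ and $\epsilon_{j+1}=\epsilon_j^{1+\tau/2}$. The parameters $p_j$ stay small and converge to some $p_\infty$, with $|p_j-p_\infty|\le C\epsilon_j^{1/2}$. From now on we use the frame of $g=g_{p_\infty}$. We put $\mathbf a=\exp((\log T_0)H)$ and $\mathfrak p=\mathrm{span}(H,V)$, which is a subalgebra.

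Concatenating the steps gives diffeomorphisms $G_l$ and vector fields $X_l$, for $l\ge0$. The field $X_0$ spans $\ker\Omega$, and $(G_l)_*X_l$ is parallel to $X_{l+1}$. If $l$ belongs to the $j$-th round, then $T_0^l\le\prod_{i\le j}\epsilon_i^{-\tau}=(\epsilon/\epsilon_{j+1})^2$. Thus $\epsilon_j^{1/2}\le\epsilon_{j+1}^{1/4}\le\epsilon^{1/4}T_0^{-l/8}$, and
$$\mathrm{dist}_{C^1}(G_l,\varphi^H_{\log T_0})+\|X_l-U\|_1\le d_l:=C\epsilon^{1/4}T_0^{-l/8}.$$

*Definition of $F$.* For $x\in\mathcal M$, put $x_l=G_{l-1}\circ\dots\circ G_0(x)$. We look for small $w_l\in\mathfrak{sl}(2,\mathbb R)$ with $x_{l+1}\exp w_{l+1}=x_l\exp(w_l)\mathbf a$. This is a recurrence
$$w_{l+1}=\mathrm{Ad}(\mathbf a^{-1})w_l+E_l(x_l,w_l),\qquad\|E_l\|_{C^1}\le Cd_l,$$
where $\mathrm{Ad}(\mathbf a^{-1})=\mathrm{diag}(T_0^{-1},1,T_0)$ in the basis $(U,H,V)$. The conditions $w_0\in\mathfrak p$ and $w_l\to0$ turn it into
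$$w_l^U=\sum_{i<l}T_0^{i+1-l}E_i^U,\qquad w_l^H=-\sum_{i\ge l}E_i^H,\qquad w_l^V=-\sum_{i\ge l}T_0^{l-i-1}E_i^V .$$
Since $\sum d_l$ is small, the contraction principle gives a unique small solution, and it tends to $0$. Moreover,
$$\sup_l|w_l(x)-w_l(x')|\le C\sum_ld_l\min\{1,(2T_0)^l\,\mathrm{dist}(x,x')\}.$$
So $F(x)=x\exp w_0(x)$ is Hölder continuous. The points $F(x)\mathbf a^l$ and $x_l$ are always close, and their distance tends to $0$.

*$F$ maps orbits onto horocycles.* The map $G_l$ multiplies lengths along the orbits of $X_l$ by $T_0^{-1}(1+O(d_l))$. Let $x'=\varphi^{X_0}_s(x)$ with $|s|$ small. Then $\mathrm{dist}(x_l,x'_l)\le CT_0^{-l}|s|$. Writing $F(x')=F(x)\exp u$, we deduce that $\mathrm{Ad}(\mathbf a^{-l})u$ stays small and tends to $0$. Hence $u=\sigma(s)U$ for some real number $\sigma(s)$.

Since $x'\in F(x')\exp\mathfrak p$, the number $\sigma(s)$ is the first coordinate of $x'$ in the chart
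$$\mathbb R\times\mathfrak p\ni(\sigma,w)\mapsto F(x)\exp(\sigma U)\exp w .$$
So $\sigma$ is smooth in $s$. Its derivative at $0$ is close to $1$ and depends continuously on $x$.

*$F$ is a homeomorphism.* Suppose $F(x)=F(x')$. Then $x'_l=x_l\exp u_l$, where $u_0\in\mathfrak p$, the $u_l$ are small, and $u_l\to0$. Also
$$u_{l+1}=\mathrm{Ad}(\mathbf a^{-1})u_l+O(d_l|u_l|).$$
This recurrence preserves the cone $|u^U|\le|u^{\mathfrak p}|$. In that cone, $|u^{\mathfrak p}_{l+1}|\ge(1-Cd_l)|u_l^{\mathfrak p}|$. Since $\prod(1-Cd_l)>0$, we get $u_0=0$. Thus $F$ is injective, and it is a homeomorphism by invariance of domain. This proves (d).

*Growth of the differential.* On the transverse bundles, $G_l$ acts by $\mathrm{diag}(1,T_0)+O(d_l)$. So $G_{l-1}\circ\dots\circ G_0$ acts with norm at most $CT_0^l$, and its inverse acts with norm at most $C$.

Given $|t|\ge1$, choose $l$ with $T_0^{l-1}\le|t|<T_0^l$. An orbit segment of length $|t|$ is mapped to an orbit segment of $X_l$ of bounded length, and the linear holonomy of the latter is bounded. Hence the transverse part of $D\widetilde h_t$ is $O(|t|)$. The time derivative of the component along $\widetilde U$ is bounded by a constant times the transverse part. So that component is $O(t^2)$. ∎

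## 7. Proof of Proposition 9

In this section constants depend only on $k$ and on the family of metrics. Put $\mathbf u_t=\exp(tU)$. For $|t|\le2$, write
$$\phi_t(x)=x\exp(\zeta_t(x))\,\mathbf u_t,$$
so that $\|\zeta_t\|_r\le C\|\xi\|_r$ for $r\le k$. Define
$$\bar\zeta=\int\chi(t)\zeta_t\,dt,\qquad\Phi(x)=x\exp\bar\zeta(x),\qquad\Psi_t=\varphi^U_{-t}\circ\phi_t\circ\Phi^{-1}.$$
Then $\Psi_t(x)=x\exp w_t(x)$, where $\|w_t\|_r\le C\|\xi\|_r$ for $1\le r\le k$. In the $C^1$ norm, $w_t=\zeta_t-\bar\zeta+O(\|\xi\|_2^2)$.

We first prove that, for a function $f$, a smooth weight $\psi$ supported in $[-1,1]$, and $1\le r\le k$,
$$\Big\|\int\psi(t)\,f\circ\phi_t\circ\Phi^{-1}\,dt\Big\|_r\le C_\psi\big(\|f\|'_r+\|\xi\|_1\|f\|_r+\|\xi\|_r\|f\|_1\big). \tag{11}$$

Let $D$ be a word of length at most $r$. By the chain rule and interpolation, for any function $h$,
$$D(h\circ\Psi_t)=(Dh)\circ\Psi_t+O\big(\|w_t\|_1\|h\|_r+\|w_t\|_r\|h\|_1\big).$$
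Take $h=f\circ\varphi_t^U$. Then $Dh$ is a combination, with coefficients polynomial in $t$, of terms $(U^jD'f)\circ\varphi^U_t$. Here $D'$ is a word in $H,V$, and the total length is at most $r$.

So it suffices to bound $\int\psi_1(t)(U^jD'f)\circ\phi_t\,dt$ for smooth weights $\psi_1$. If $j\ge1$, write the outermost $U$ as $X-\xi$. The part containing $\xi$ is $O(\|\xi\|_0\|f\|_r)$. The part containing $X$ is a derivative in $t$, and we integrate it by parts. After $j$ steps we are left with $O(\|D'f\|_0)$. This proves (11).

*The vector field.* Put $\sigma_t=\exp(\zeta_t)\mathbf u_t$. The cocycle identity gives
$$\exp\zeta_t(\phi_sx)=\sigma_s(x)^{-1}\sigma_{t+s}(x)\,\mathbf u_{-t}.$$
Differentiating at $s=0$,
$$e^{-\zeta_t}X(e^{\zeta_t})=U+\mathrm{Ad}(\mathbf u_t)(\xi\circ\phi_t)-\mathrm{Ad}(e^{-\zeta_t})(U+\xi).$$
Thus $X\zeta_t$ is a smooth function of $t$, $\zeta_t$, $\xi$ and $\xi\circ\phi_t$, and involves none of their derivatives. Its linear part is $[\zeta_t,U]-\xi+\mathrm{Ad}(\mathbf u_t)(\xi\circ\phi_t)$.

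On the other hand, $D\Phi(X)=\mathrm{Ad}(e^{-\bar\zeta})(U+\xi)+e^{-\bar\zeta}X(e^{\bar\zeta})$. Substituting, the terms $\xi$ and $[\bar\zeta,U]$ cancel, and we obtain
$$\Phi_*X=U+\int\chi(t)\,\mathrm{Ad}(\mathbf u_t)\big(\xi\circ\phi_t\circ\Phi^{-1}\big)\,dt+Q .$$
The remainder $Q$ vanishes to second order in quantities whose $C^r$ norms are at most $C\|\xi\|_r$. Hence $\|Q\|_k\le C\|\xi\|_1\|\xi\|_k$. Dividing by the $U$-component gives $\|\xi^\sharp\|_k\le C\|\Phi_*X-U\|_k$. The bound for $\xi^\sharp$ now follows from (11).

*The form.* Since $\phi_t$ preserves $\Omega$, we have $\Phi_*\Omega=(\phi_t\circ\Phi^{-1})^*\Omega$ for every $t$. Averaging in $t$,
$$\beta^\sharp=\int\chi(t)(\Psi_t^*\Omega_0-\Omega_0)\,dt+\int\chi(t)\,\Psi_t^*(\varphi^U_t)^*\beta\,dt .$$

The first integral is $O(\|\xi\|_k)$ in $C^{k-1}$. In $C^0$ it is $O(\|\xi\|_2^2)$, because its linear part is the Lie derivative of $\Omega_0$ along $\int\chi(t)(\zeta_t-\bar\zeta)\,dt=0$.

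The second integral differs from $A\beta$ by $O(\|\xi\|_1\|\beta\|_1)$ in $C^0$. In $C^{k-1}$, and up to an error $O(\|\xi\|_k+\|\xi\|_1\|\beta\|_{k-1})$, its components are sums of integrals as in (11), with $f$ a component of $\beta$. Applying (11) with $r=k-1$ finishes the proof. ∎

## 8. Closed orbits and conjugate points

Conjugate points were used to bound the periods of magnetic orbits by Ginzburg and Gürel [GG] and by Assenza [As]. We give a direct argument which applies to all exact perturbations. It uses Birkhoff's shortening process and the idea of deforming in disjoint regions from the min-max theory of Almgren and Pitts [Pi].

**Proposition 12.** *Let $\Omega$ be exact, with $\|\Omega-\Omega_0\|_6$ small. Then either $X$ has a closed orbit, or $\sup_{t\ge0}|\Delta_t(x)|<\infty$ for some $x$.*

We first describe the orbits as extremals. Write $\Omega=d\theta$, with $\theta$ close to $\widehat V$. The integral of $(\varphi_s^H)^*\widehat V$ over a fibre is $-\pi e^s$. By the implicit function theorem, there is a small smooth function $s$ on $\Sigma$ such that the pullback of $\theta$ by $x\mapsto x\exp(s(\pi x)H)$ has integral $-\pi$ over every fibre. We make this change of coordinates and subtract an exact form. Then $\theta=\widehat V+\alpha$, with $\alpha$ small and $\alpha(\Theta)=0$.

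The form $\widehat Y+2\alpha$ vanishes on the fibres, so it defines a map $\mathcal M\to T^*\Sigma$. This map is $C^2$-close to the standard embedding. Its image is therefore the unit cotangent bundle of a Finsler norm $\mathcal F$. We have $2\Omega=d(\widehat Y+2\alpha)-d\widehat\Theta$, and $d\widehat\Theta$ is the pullback of an area form. Let $\vartheta$ be a primitive of that area form on $\mathbb H^2$. By the Legendre transform, the orbits of $X$ correspond to the extremals of
$$S(\gamma)=\ell(\gamma)-\int_\gamma\vartheta,\qquad \ell(\gamma)=\int\mathcal F(\dot\gamma),$$
for curves $\gamma$ in $\mathbb H^2$. Conjugate points correspond to returns of the fibre direction to itself, modulo $X$. Up to boundary terms, $S$ is $\Gamma$-invariant. We give curves the $W^{1,1}$ topology in a global chart $\mathbb H^2\cong\mathbb R^2$.

Near any point we can choose $\vartheta$ so that $\mathcal F-\vartheta$ is a Finsler norm between $\frac12\mathcal F$ and $2\mathcal F$. Hence there is $\ell_*>0$ with the following properties.

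- A loop of length at most $\ell_*$ has $S\ge\ell/2$.
- The endpoints $x,y$ of an arc of length at most $\ell_*$ are joined by a unique short extremal, of at most four times that length. It minimizes $S$ strictly, up to reparametrization, among arcs of length at most $10\ell_*$. Its action $S(x,y)$ is continuous, and smooth for $x\neq y$.

Replacing longer and longer initial pieces of such an arc by short extremals is a deformation along which $S$ does not increase. We call it *straightening*.

Assume from now on that both alternatives of Proposition 12 fail. Then every extremal ray contains a point conjugate to its initial point. The fibre direction is $C^1$-close to the line $y=0$ in (3), so it is crossed transversally. By compactness, there is $L_0\ge1$ such that every extremal of length at least $L_0/4$ has such a conjugate point in its interior.

**Lemma 13.** *There is $\eta>0$ such that every arc of length $L_0$ can be deformed, with fixed endpoints and through arcs of length at most $5L_0$, so that $S$ never increases and decreases by at least $\eta$ in total.*

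*Proof.* Otherwise there are unit speed arcs $\gamma_n$ for which no such deformation gains $1/n$. After translating by $\Gamma$ and passing to a subsequence, they converge uniformly to a curve $\gamma$.

Straightening any short subarc gains less than $1/n$. So $S(\gamma_n|_{[s,t]})\to S(\gamma(s),\gamma(t))$ for $0<t-s\le\ell_*$. These limits are additive in the interval, so $\gamma$ traces an extremal. The local comparison with $\mathcal F$ shows that its piece over $[s,t]$ has length at least $(t-s)/4$. Thus $\gamma$ has a conjugate point in its interior.

Fix a fine subdivision $t_0<\dots<t_N$. By Jacobi's theorem, the function $\sum S(x_i,x_{i+1})$ of the interior vertices has a direction of negative second derivative at $x_i=\gamma(t_i)$. For large $n$, straighten $\gamma_n$ between the times $t_i$, and move the vertices along this direction. The action is uniformly strictly concave on a fixed interval of the deformation parameter. So in one of the two senses it decreases monotonically, by an amount independent of $n$. This is a contradiction. ∎

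*Proof of Proposition 12.* Apply Lemma 13 repeatedly to an arc whose endpoints are at distance greater than $L_0$. This makes its action as negative as we wish. So there are loops with $S<0$.

Let $c$ be the infimum of $\max_tS(\gamma_t)$ over continuous paths of loops $(\gamma_t)_{t\in[0,1]}$ from a constant loop to a loop with $S<0$. Every such path contains a loop of length $\ell_*$, so $c\ge\ell_*/2$. We may assume $\eta\le c$. Take a path with $\max S<c+\varepsilon$, where $\varepsilon<\eta/6$ will be chosen later. Put $\varepsilon'=\min\{\varepsilon,|S(\gamma_1)|/3\}$.

*Long loops.* Let $\mathcal T=\{t:\ell(\gamma_t)\ge6L_0\}$. For $t\in\mathcal T$, choose two arcs of $\gamma_t$ of length $L_0$, separated on both sides by length at least $2L_0$. Lemma 13 gives a deformation $\gamma_t+D^s$, $s\in[0,1]$, supported in each of them. By continuity, $t$ has a neighbourhood $O_t$ such that, for $t'\in O_t$ and for both deformations,
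$$S(\gamma_{t'}+D^s)\le S(\gamma_{t'})+\varepsilon',\qquad S(\gamma_{t'}+D^1)\le S(\gamma_{t'})-\eta+\varepsilon',$$
and the length increases by at most $6L_0$. We also require that the lengths of corresponding arcs of $\gamma_t$ and $\gamma_{t'}$ differ by at most $L_0/4$.

Take $t_i=i/n$, with $n$ so large that, whenever $t_i\in\mathcal T$, the interval $[t_{i-1},t_{i+1}]\cap[0,1]$ lies in some $O_t$. For each such $i$, choose one of the two deformations attached to that $O_t$, and call it $D_i$. We choose inductively so that the support of $D_i$ is disjoint from that of $D_{i-1}$, when the latter is defined. This is possible: measured along $\gamma_{t_i}$, the support of $D_{i-1}$ has length at most $\frac54L_0$, while the two candidates are at least $\frac74L_0$ apart.

Let $s_i\colon[0,1]\to[0,1]$ be continuous, equal to $1$ when $|t-t_i|\le1/2n$, and equal to $0$ when $|t-t_i|\ge1/n$. Put
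$$\gamma'_t=\gamma_t+\sum_{t_i\in\mathcal T}D_i^{s_i(t)}.$$
At most two terms of the sum are non-zero, and their supports are disjoint, so their effects on $S$ add. For large $n$, the new path is admissible and has $\max S<c+3\varepsilon$.

If the point $t_i$ nearest to $t$ lies in $\mathcal T$, then $S(\gamma'_t)<c-\eta/2$. Otherwise, for large $n$, we have $\ell(\gamma_t)\le7L_0$ and so $\ell(\gamma'_t)\le20L_0$.

*Short loops.* Consider the loops with $\ell\le20L_0$ and $S\ge c/2$. Their lengths are bounded below. Fix $N\ge160L_0/\ell_*$. Cut each loop into $N$ pieces of lengths between $\ell/2N$ and $2\ell/N$, continuously in the loop; for example, divide equally the length measure plus a small multiple of Lebesgue measure. Straighten the pieces, and then straighten between the midpoints of consecutive sides.

This continuous deformation does not increase $S$. We claim that it decreases $S$ by at least some $\eta'>0$, which does not depend on $\varepsilon$. If not, a sequence of the intermediate polygons converges, modulo $\Gamma$, to a polygon with non-degenerate sides and no corners. That polygon is a closed extremal, contrary to our assumption.

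Apply this deformation fully to the loops $\gamma'_t$ with $S\ge c-\eta/4$, and cut it off where $S\le c-\eta/2$. We obtain an admissible path with
$$\max S\le\max\{c-\eta/4,\ c+3\varepsilon-\eta'\}.$$
For $\varepsilon<\eta'/3$, this contradicts the definition of $c$. ∎

## 9. Proof of Theorem 2

The flows of $\widetilde U$ and $X$ differ by a smooth time-change, so we may work with $X$.

*(a) implies (b).* The unique invariant measure has full support, so the flow is minimal.

Suppose that $\Omega$ is not exact. By Poincaré duality there is a closed 1-form $\kappa$ with $\int\kappa(X)\rho\omega>0$. By unique ergodicity, the closed form $\frac1t\int_0^t\phi_s^*\kappa\,ds$ is positive on $X$ for large $t$. By Tischler's theorem [Ti], $\mathcal M$ then fibres over the circle. The class of a fibre of $\pi$ is central, of infinite order, and torsion in homology. It would therefore lie in the fundamental group of the fibre surface, which would have to be a torus. Then $\pi_1(\mathcal M)$ would be solvable, which is false. So $\Omega$ is exact.

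Finally, Taubes proved that an exact, uniquely ergodic, volume-preserving vector field on a closed 3-manifold has zero helicity [Ta, Theorem 1].

*(b) implies (c).* There are no closed orbits. By Proposition 12, $\Delta_t(x)$ is bounded for $t\ge0$ at some point $x$. By almost additivity, $\Delta_t$ is uniformly bounded on the forward orbit of $x$. This orbit is dense, so $\Delta_t$ is uniformly bounded on $\mathcal M$. Hence $\mathrm{Ru}(\Omega)=0$.

*(c) implies (d).* This, together with the bound on $D\widetilde h_t$, is Proposition 11.

*(d) implies (a).* A continuous time-change induces a bijection between invariant probability measures, and the horocycle flow is uniquely ergodic [Fu]. ∎
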